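\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Optimal regularity for Bellman equations in 2D]{The sharp Evans--Krylov exponent and optimal regularity for Bellman equations in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that solutions to concave uniformly elliptic equations in 2D are $C^{2,\alpha_*}$, with an explicit and optimal $\alpha_*\approx 0.8824$ that does not depend on the ellipticity constants. We also find the best H\"older exponent of the Hessian for each Bellman equation in 2D. In particular, the $C^{2,1}$ estimate known for two operators extends to Pucci's equation and to other symmetric families.
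\end{abstract}

\maketitle

\section{Introduction}

The Bellman equation associated to a compact family $\mathcal A$ of symmetric matrices is
\begin{equation}\label{BE}
\min_{A\in\mathcal A}\ \tr(AD^2v)=0,\qquad \lambda I\le A\le\Lambda I .
\end{equation}
It is the model case of the equation
\begin{equation}\label{F}
F(D^2v)=0,
\end{equation}
where $F$ is concave and $\lambda\tr M'\le F(M+M')-F(M)\le\Lambda\tr M'$ for $M'\ge0$. By the theorem of Evans and Krylov \cite{E,K}, viscosity solutions are $C^{2,\alpha}$ for some $\alpha>0$ depending on the dimension and on $\Lambda/\lambda$.

This paper is about the best value of $\alpha$ in the plane. When $\mathcal A$ consists of two matrices, Caffarelli, De Silva and Savin \cite{CDS} proved that $v\in C^{2,1}$. Recently Fern\'andez-Real \cite{FR} showed that this fails for three matrices, by constructing a homogeneous solution of degree $2+\arctan2/\arctan3\approx2.886$. He points out that the optimal exponent, and the possible homogeneities below $3$, remain unknown even in 2D. We determine both. Set
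\begin{equation}\label{astar}
\alpha_*:=\min_{\pi/3\le\eta\le\pi/2}\ \frac{2\eta}{\pi-\eta+\arccos(2\cos\eta)}\approx0.8824 .
\end{equation}

\begin{thm}\label{T1}
Let $v$ solve \eqref{F} in $B_1\subset\R^2$. Then
$$\|v\|_{C^{2,\alpha_*}(B_{1/2})}\le C(\lambda,\Lambda)\left(\|v\|_{L^\infty(B_1)}+|F(0)|\right).$$
The exponent cannot be increased: there is an equation \eqref{BE} with three operators which has a nonzero solution homogeneous of degree $2+\alpha_*$.
\end{thm}

Replacing $v$ by $-v$ gives the same result for convex $F$.

For a given family $\mathcal A$ one can be more precise. Write $z=x_1+ix_2$, and denote by $a\cdot w$ the Euclidean product in $\C$. Then
$$\tr(AD^2v)=2\tr A\,(v_{z\bar z}-a_A\cdot v_{zz}),\qquad a_A:=\frac{A_{22}-A_{11}+2iA_{12}}{\tr A}.$$
Let $K$ be the convex hull of the points $a_A$, $A\in\mathcal A$. It is a compact subset of the unit disc $\D$. Let $h(\theta)=h_K(\theta):=\max_{a\in K}a\cdot e^{i\theta}$ be its support function. We denote by $\nu(K)$ the largest $\nu$ for which
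\begin{equation}\label{ODE}
p'=\frac{i\nu}{1-h^2}\left(p-(h+ih')e^{i\theta}\,\bar p\right)
\end{equation}
has a $2\pi$-periodic solution $p(\theta)\in\C\setminus\{0\}$ with winding number $2$.

\begin{thm}\label{T2}
Let $v$ solve \eqref{BE} in $B_1\subset\R^2$. Then
$$\|v\|_{C^{2,\alpha}(B_{1/2})}\le C(\lambda,\Lambda)\|v\|_{L^\infty(B_1)},\qquad \alpha:=\frac1{\max\{\nu(K),2\}-1}.$$
If $\nu(K)>2$, then \eqref{BE} has a nonzero solution homogeneous of degree $2+\alpha$. Thus all solutions are locally $C^{2,1}$ if and only if $\nu(K)\le2$.
\end{thm}

For two operators $K$ is a segment and $\nu(K)=2$, so we recover the $C^{2,1}$ estimate of \cite{CDS}. The criterion applies to many other families.

\begin{thm}\label{T3}
Assume that $\mathcal A$ is invariant under the rotation of $\R^2$ by the angle $\pi/m$, for an integer $m=2$ or $m\ge4$. Then solutions to \eqref{BE} in $B_1$ satisfy
$$\|v\|_{C^{2,1}(B_{1/2})}\le C(\lambda,\Lambda)\|v\|_{L^\infty(B_1)}.$$
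In particular this holds for Pucci's extremal equations.
\end{thm}

The idea of the proofs is to regard the point $z$ as a function of the Hessian. Equation \eqref{F} can be written as
\begin{equation}\label{Phi}
v_{z\bar z}=\Phi(v_{zz}),\qquad\Phi:\C\to\R\ \text{ convex},\quad|\nabla\Phi|\le k<1 .
\end{equation}
Where $w=v_{zz}$ is invertible, its inverse $z=Z(w)$ solves the \emph{linear} system
\begin{equation}\label{LS}
dZ\wedge dw+d\bar Z\wedge d\Phi=0 .
\end{equation}
When $\Phi$ is homogeneous, separation of variables in \eqref{LS} leads to \eqref{ODE}. Most of the paper is spent on the next two statements about these linear problems.

\begin{thm}\label{T4}
For every compact convex set $K\subset\D$,
$$\nu(K)\le\nu_*:=1+1/\alpha_*,$$
with equality for a suitable equilateral triangle. If $e^{2\pi i/m}K=K$ with $m=2$ or $m\ge4$, then $\nu(K)\le2$.
\end{thm}

\begin{thm}\label{T5}
Let $\Phi$ be smooth and as in \eqref{Phi}. Let $Z$ be a smooth homeomorphism of $\C$ which solves \eqref{LS}, with $Z(0)=0$. Then
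\begin{equation}\label{growth}
|Z(w_2)|\le C(k)\left(\frac{|w_2|}{|w_1|}\right)^{1/\alpha_*}|Z(w_1)|\qquad\text{for }0<|w_1|\le|w_2| .
\end{equation}
\end{thm}

In 2D, $C^{2,\alpha}$ estimates hold without concavity and are due to Nirenberg \cite{N}. Explicit exponents follow from the work of Baernstein and Kovalev \cite{BK}; see also \cite{G,HoZ}. For the larger class of autonomous Beltrami equations we refer to \cite{ACFJK} and to the recent sharp result of Huang and Zhu \cite{HuZ}. The exponents in these works depend on the ellipticity constants. Theorem \ref{T1} shows that concavity removes this dependence.

No such statement is possible in dimension $n\ge4$, where two operators already produce every homogeneity in $(2,3)$, see \cite{FR}. Our arguments are two-dimensional, and they leave open the question of $C^{2,1}$ regularity for two operators in $\R^3$.

Several ingredients come from earlier work. The extremal solution has the same threefold structure as the planar example in \cite{FR}, with the ellipticity ratio $3$ replaced by approximately $4.16$; what is new is that no concave equation does worse. The hodograph transform is classical, and Iwaniec and Manfredi \cite{IM} used it to find the optimal regularity of planar $p$-harmonic functions. We compare $v_{zz}$ with global solutions of \eqref{LS} by a topological argument, in which they play the role of the two-plane solutions of \cite{CDS}. Theorem \ref{T5} combines a frequency function in the spirit of Almgren \cite{A} with Temple's inequality \cite{T}. The equation \eqref{psi} below is the ``bicycle equation'', whose relation to hyperbolic geometry is described in \cite{FLT}.

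Section 2 deals with the eigenvalue $\nu(K)$ and contains the proof of Theorem \ref{T4}. Theorem \ref{T5} is obtained in Section 3. In Section 4 we return to the nonlinear equation and deduce Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\section{An eigenvalue problem for convex sets}

We begin with some notation and with the basic properties of \eqref{ODE}. Throughout the paper $c,C$ are positive constants which depend only on $k$, or in Section 4 on $\lambda,\Lambda$.

Write $p\times q=\Im(\bar pq)$. If $X,X_1$ are traceless $\R$-linear maps of $\C$, then $p\times Xq$ is symmetric in $p,q$, and $XX_1+X_1X$ is a multiple of the identity.

A $2\pi$-periodic Lipschitz function $h$ is \emph{admissible} if $h^2+h'^2\le k^2<1$. Set $a(\theta)=(h+ih')e^{i\theta}$. If $h=h_K$, then $a(\theta)$ is the point of $\p K$ with outer normal $e^{i\theta}$, so $h_K$ is admissible when $K\subset\{|a|\le k\}$. Define
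\begin{equation}\label{N}
N\zeta:=\frac{e^{i\theta}\zeta+h\bar\zeta}{\sqrt{1-h^2}},\qquad\text{so that}\quad\det N=1,\quad N^{-1}p=\frac{e^{-i\theta}p-h\bar p}{\sqrt{1-h^2}} .
\end{equation}
The traceless map $Q:=N'N^{-1}$ is given by
$$Qp=\frac{i(p-a\bar p)}{1-h^2},\qquad\text{and}\qquad c|p|^2\le p\times Qp\le C|p|^2 .$$
Thus \eqref{ODE} is $p'=\nu Qp$, and $\omega=\arg p$ solves
\begin{equation}\label{omega}
\omega'=\nu\,\frac{1-\Re(ae^{-2i\omega})}{1-h^2}.
\end{equation}
We call $\omega(2\pi)-\omega(0)$ the \emph{increment} of the solution. The flow of \eqref{omega} preserves order and commutes with $\omega\mapsto\omega+\pi$. Hence the increments of two solutions differ by less than $\pi$, and the sign of $\omega(\theta+2\pi)-\omega(\theta)-4\pi$ is independent of $\theta$.

Suppose that $\nu$ and $N$ depend on a parameter, and denote the derivative in it by a dot. If $p(0)$ is kept fixed, integrating $(p\times\dot p)'$ gives
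\begin{equation}\label{var}
|p(2\pi)|^2\,\dot\omega(2\pi)=\int_0^{2\pi}p\times(\dot\nu Q+\nu\dot Q)p\,d\theta .
\end{equation}
The map $X:=\dot NN^{-1}$ is traceless and $\dot Q=X'+XQ-QX$. Therefore, for \emph{any} Lipschitz function $p$,
\begin{equation}\label{key}
\int_0^{2\pi}p\times\dot Qp\,d\theta=\Big[p\times Xp\Big]_0^{2\pi}+2\int_0^{2\pi}p\times X(Qp-p')\,d\theta .
\end{equation}
The point of this identity is that the right hand side does not contain $X'$.

\begin{defn}
For admissible $h$, $\nu(h)$ is the value of $\nu$ for which the smallest increment of a solution to \eqref{omega} equals $4\pi$.
\end{defn}

\begin{lem}\label{basic}
The number $\nu(h)$ is well defined and $c\le\nu(h)\le C$. It is the largest $\nu$ for which \eqref{ODE} has a periodic solution with winding number $2$. For admissible $h,\tilde h$,
$$|\nu(h)-\nu(\tilde h)|\le C\|h-\tilde h\|_{L^\infty}.$$
\end{lem}

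\begin{proof}
For $\nu\ge0$ the increments lie between $c\nu$ and $C\nu$. By \eqref{var} they are strictly increasing in $\nu$, with derivative between two positive constants as long as $\nu$ stays bounded. This gives the first assertion.

Since $Q$ is traceless, $\p\omega(2\pi)/\p\omega(0)=|p(0)|^2/|p(2\pi)|^2$. This equals $1$ for a solution with the smallest increment, so for $\nu=\nu(h)$ such a solution is periodic. For $\nu>\nu(h)$ all increments exceed $4\pi$.

Finally, the functions $(1-\tau)h+\tau\tilde h$ are admissible, and along this path $|X|\le C\|h-\tilde h\|_{L^\infty}$. By \eqref{var} and \eqref{key}, for fixed bounded $\nu$ each increment changes by at most $C\|h-\tilde h\|_{L^\infty}$. The last assertion follows.
\end{proof}

Next we rewrite \eqref{ODE} in terms of hyperbolic geometry. The traceless maps of $\C$ have the form $p\mapsto i(\beta\bar p-\tau p)$ with $\beta\in\C$, $\tau\in\R$. They form a Minkowski space with product $\langle X,X_1\rangle=\frac12\tr(XX_1)$ and quadratic form $|\beta|^2-\tau^2$, in which orthogonal elements anticommute. The maps
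$$I_ap:=\frac{i(p-a\bar p)}{\sqrt{1-|a|^2}},\qquad a\in\D,\qquad I_a^2=-1,$$
fill one sheet of the unit hyperboloid. This identifies $\D$ with the Klein model of the hyperbolic plane, whose geodesics are the chords. The group $SL_2(\R)$ acts isometrically by conjugation, and $\exp(tI_a)$ is the rotation about $a$ by the angle $2t$. To $p\ne0$ we associate the ideal point $p/\bar p\in\p\D$; this correspondence is equivariant.

Let $h=h_K$ and define $Ep:=N(i\bar p)$. Then $E$ is traceless, and
$$E^2=1,\qquad Q=E'E,\qquad\langle E,I_b\rangle=\frac{h-b\cdot e^{i\theta}}{\sqrt{1-h^2}\sqrt{1-|b|^2}} .$$
So $E(\theta)$ is the unit normal of the supporting line of $K$ in the direction $e^{i\theta}$.

Let $K$ be a polygon with vertices $a_j$, and put $I_j=I_{a_j}$. On the interval where $a(\theta)=a_j$ we have $Q=\phi'I_j$ for an increasing function $\phi(\theta)$. Since $E'=QE$ and $E$ anticommutes with $I_j$,
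\begin{equation}\label{rot}
E=\exp(\tfrac\phi2I_j)\,E_0\exp(-\tfrac\phi2I_j),\qquad p=\exp(\nu\phi I_j)\,p_0 .
\end{equation}
Hence $\phi$ is the hyperbolic angle through which the supporting line turns about $a_j$. If $K$ is a point, $\phi$ runs over one interval of length $2\pi$. If $K$ is a segment, it runs over two intervals of length $\pi$. In both cases all increments equal $4\pi$ when $\nu=2$, so
\begin{equation}\label{seg}
\nu(K)=2\quad\text{if $K$ is a point or a segment.}
\end{equation}

Now let the polygon have nonempty interior and hyperbolic exterior angles $2\eta_j\in(0,\pi)$. We travel along $\p K$ counterclockwise. On the sides we use hyperbolic arclength $\ell$, and at $a_j$ we stop and turn, with parameter $\phi\in[-\eta_j,\eta_j]$. Both $p$ and $E$ are constant on the sides. Let $G\in SL_2(\R)$, chosen continuously, send $0$ to the current point and the direction of $1$ to the \emph{backward} tangent. Denote complex conjugation by $R$. Then $G=G_0e^{i\phi/2}$ at a vertex, $G=G_0\exp(-\ell R/2)$ on a side, and $G^{-1}EG=\pm R$ with a fixed sign. Put
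$$Y:=(G^{-1}p)^2\in\C,\qquad\psi:=\arg Y,\qquad\sigma:=2\nu-1 .$$
Then $p\times Ep=\mp\Im Y$, and by \eqref{rot}
\begin{align}
\frac{dY}{d\phi}&=i\sigma Y\quad\text{at the vertices},&\frac{dY}{d\ell}&=|Y|\quad\text{on the sides},\label{Y}\\
\frac{d\psi}{d\phi}&=\sigma\quad\text{at the vertices},&\frac{d\psi}{d\ell}&=-\sin\psi\quad\text{on the sides}.\label{psi}
\end{align}
Geometrically, $\psi$ is the angle from the backward tangent to the ray which points to $p/\bar p$.

In one circuit the tangent makes one full turn, so the path $G$ is homotopic to $G_0e^{it}$, $0\le t\le\pi$. Hence the increment of $\omega$ is greater than, equal to, or less than $4\pi$ according as the increment of $\psi$ is greater than, equal to, or less than $6\pi$. Thus
$$\sigma(K):=2\nu(K)-1$$
is the value of $\sigma$ for which the smallest increment of $\psi$ in a circuit is $6\pi$. It depends only on the lengths of the sides and on the angles.

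\begin{lem}[Equilateral triangles]\label{equi}
Let $K$ be a hyperbolic equilateral triangle with exterior angles $2\eta$, $\eta\in(\pi/3,\pi/2)$. Then
$$\frac1{\nu(K)-1}=\frac{2\eta}{\pi-\eta+\arccos(2\cos\eta)} .$$
The largest value of $\nu$ among these triangles is $\nu_*$.
\end{lem}

\begin{proof}
The sides have length $L$ with $\cosh(L/2)=1/(2\cos\eta)$. On a side where $\psi$ decreases we have $\sin\psi=1/\cosh(\ell-\ell_0)$. So the largest possible decrease is
$$\int_{-L/2}^{L/2}\frac{d\ell}{\cosh\ell}=2\beta,\qquad\beta:=\arccos(2\cos\eta).$$
Take $\sigma=(\pi+\beta)/\eta$. Over one side and one vertex $\psi$ increases by at least $2\sigma\eta-2\beta=2\pi$, with equality for some initial value. For that value equality repeats on the other two sides. Thus $\sigma(K)=(\pi+\beta)/\eta$, which is the stated formula.

The quotient in \eqref{astar} equals $1$ at both endpoints and $\arctan2/\arctan3<1$ at $\eta=\arctan2$. Hence its minimum is attained in the interior.
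\end{proof}

\begin{lem}[Long polygons]\label{long}
Let $K_j$ be convex polygons with at most $n$ vertices, whose hyperbolic diameters tend to infinity. Then $\limsup\sigma(K_j)\le3$.
\end{lem}

\begin{proof}
By \eqref{seg} we may assume that $K_j$ has nonempty interior. Fix $\sigma\in(3,5)$ and let $\delta=(\sigma-3)\pi/2\in(0,\pi)$. It suffices to show that, for large $j$, all increments of $\psi$ exceed $6\pi$.

Let $S$ be the longest side of $K_j$. The orthogonal projections of the vertices cut $S$ into at most $n$ pieces. After an isometry, $S$ lies on the real axis and the longest piece is $(-t_j,t_j)$, with $t_j\to1$. In the Klein model the perpendiculars to the real axis are vertical, so there are no vertices in $\{|\Re a|<t_j\}$. Therefore $\p K_j$ crosses this strip along $S$ and along one other side $\tilde S$. Both converge to the diameter $(-1,1)$, and they are traversed in opposite directions.

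\smallskip

{\it Claim:} For large $j$, if $\psi\ge-\delta$ at the end of $S$, then $\psi\ge4\pi-\delta$ at the end of $\tilde S$. The same holds with $S$ and $\tilde S$ interchanged.

\smallskip

Let $\xi$ be the backward ideal endpoint of the line of $S$. Let $-\chi$ be the angle from the backward tangent to the ray which points to $\xi$, with $\chi=0$ on $S$. A fixed ideal point corresponds to $\nu=0$, so $\chi$ solves \eqref{psi} with $1$ in place of $\sigma$. In particular $\chi\ge0$ from $S$ on. Let $o$ be the point of $\tilde S$ on the imaginary axis. At $o$ we have $\chi\to\pi$ modulo $2\pi$ as $j\to\infty$, hence $\liminf\chi(o)\ge\pi$.

Consider
$$\Psi:=\sigma\chi-\delta=\tfrac{3\pi}2+\sigma y,\qquad y:=\chi-\tfrac\pi2 .$$
At the vertices $d\Psi/d\phi=\sigma$, while on the sides
$$\frac{d\Psi}{d\ell}+\sin\Psi=-(\sigma\cos y+\cos\sigma y).$$
The function in parentheses is nonnegative for $|y|\le\pi/2$. Indeed, it is positive at the endpoints. At a critical point $\sin\sigma y=-\sin y$, so there it is at least $(\sigma-1)\cos y$.

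It follows that $\psi\ge\Psi$ until $\chi$ reaches $\pi$. Since $\sigma\pi-\delta=3\pi+\delta$, we get $\psi\ge3\pi+\delta/2$ at $o$ or earlier, and \eqref{psi} preserves this inequality. The length of $\tilde S$ after $o$ tends to infinity, and the solution of $\psi'=-\sin\psi$ which starts at $3\pi+\delta/2$ tends to $4\pi$. This proves the first statement of the claim. We only used that the two sides converge to the same diameter with opposite directions, so the second statement follows as well.

\smallskip

Applying the claim twice, a solution with initial value in $[-\delta,2\pi-\delta)$ is at least $8\pi-\delta$ after one circuit. Its increment exceeds $6\pi$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T4}$]
Fix $m\ge1$ and $n$. Let $\mathcal P$ be the class of convex hulls of at most $n$ points of $\D$ which are invariant under multiplication by $e^{2\pi i/m}$. Assume that $\sup_{\mathcal P}\sigma>3$. We show that the supremum is attained by a triangle, so that $m\in\{1,3\}$, and that for $m=1$ this triangle is equilateral. The theorem then follows from Lemma \ref{equi}, since by Lemma \ref{basic} we may approximate any $K$ by inscribed polygons with the same symmetry.

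\medskip

{\bf Step 1.} \emph{A maximizer exists.} By Lemma \ref{long} a maximizing sequence has bounded diameter. We may assume that its members contain $0$: this is automatic if $m\ge2$, and is achieved by an isometry if $m=1$. They then stay in a compact subset of $\D$, and Lemma \ref{basic} gives a maximizer $K$. By \eqref{seg} it has nonempty interior.

From now on $\nu=\nu(K)$, $\sigma=\sigma(K)>3$, and $p$ is a periodic solution with winding number $2$. The corresponding $Y$ is periodic along $\p K$. Let $Y_0=Y,Y_1,\dots,Y_{m-1}$ be its shifts along $\p K$ by the rotational symmetries, and let $W=\sum Y_l$. By \eqref{Y},
\begin{equation}\label{W}
\frac{dW}{d\phi}=i\sigma W\quad\text{at the vertices},\qquad\frac{dW}{d\ell}=\sum|Y_l|>0\quad\text{on the sides}.
\end{equation}

{\bf Step 2.} \emph{At each vertex $a_j$,}
\begin{equation}\label{EL}
\int_{-\eta_j}^{\eta_j}(\Im W)\,e^{i\phi}\,d\phi=0 .
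\end{equation}
Move $a_j$ with an arbitrary velocity, and move its images under the symmetries accordingly. For small times of either sign the polygon stays in $\mathcal P$ and has the same number of vertices. Reparametrize $p'=\nu E'Ep$ so that each vertex corresponds to a fixed interval. Then $E$ is periodic, continuous and piecewise smooth, and depends smoothly on time, so \eqref{var} and \eqref{key} apply with $X=\dot EE$.

Keep $\nu$ and the initial value of $p$ fixed. By maximality the increment of $\omega$ is at least $4\pi$, with equality at time $0$. Therefore
$$0=\int p\times\dot Qp=2(1-\nu)\int p\times XQp .$$
Here $XQ=\dot EEE'E=-\dot EE'$. On the interval of a vertex $a_l$, the maps $E,E',I_l$ are an orthogonal basis of the Minkowski space. Differentiating $\langle E,E\rangle=1$ and $\langle E,I_l\rangle=0$ in time, we see that $\dot E-\langle E,\dot I_l\rangle I_l$ is a multiple of $E'$. Since $E'^2$ is a multiple of the identity and $I_lE'=-\phi'E$,
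$$p\times XQp=\langle E,\dot I_l\rangle\,(p\times Ep)\,\phi'=\mp\langle E,\dot I_l\rangle\,(\Im Y)\,\phi' .$$
Summing over the $m$ moving vertices gives $\int\langle E,\dot I_j\rangle\Im W\,d\phi=0$. By \eqref{rot}, $\langle E,\dot I_j\rangle$ is an arbitrary linear combination of $\cos\phi$ and $\sin\phi$, and \eqref{EL} follows.

\medskip

{\bf Step 3.} \emph{At each vertex $\sigma\eta_j>\pi$.} Write $\eta=\eta_j$ and $W=W_0e^{i\sigma\phi}$. Then \eqref{EL} says that $(\Im W_0)J_c(\eta)=(\Re W_0)J_s(\eta)=0$, where
\begin{align*}
J_c(\eta)&:=\int_0^\eta\cos\sigma\phi\cos\phi\,d\phi=\frac{\sigma\sin\sigma\eta\cos\eta-\cos\sigma\eta\sin\eta}{\sigma^2-1},\\
J_s(\eta)&:=\int_0^\eta\sin\sigma\phi\sin\phi\,d\phi=\frac{\sin\sigma\eta\cos\eta-\sigma\cos\sigma\eta\sin\eta}{\sigma^2-1}.
\end{align*}
Recall that $0<\eta<\pi/2$. The formulas show that $J_c$ and $J_s$ do not vanish together, and that if one of them vanishes then $\sin\sigma\eta\cos\sigma\eta>0$. Both integrals are positive when $\sigma\eta\le\pi/2$, so a zero requires $\sigma\eta>\pi$.

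Consequently, if $W_0\ne0$, then $W_0$ is real or purely imaginary, $\sigma\eta>\pi$, and $W$ is not real at $\phi=-\eta$. If $W_0=0$, then by \eqref{W} we would arrive at the next vertex with $W$ real and positive, which we have just excluded. So $W_0\ne0$ at every vertex.

\medskip

{\bf Step 4.} \emph{Conclusion.} The integer part of $\psi/\pi$ is constant on the sides and increases by $6$ in a circuit. By Step 3 it increases by at least $2$ at each vertex. Hence $K$ is a triangle and the increase is exactly $2$ at each vertex. In particular $\pi<\sigma\eta_j<3\pi/2$.

Let $m=1$, so that $W=Y$. If $W_0$ were real, $\psi$ would cross three multiples of $\pi$ at that vertex. Therefore $J_c(\eta_j)=0$ for $j=1,2,3$. But $J_c$ is strictly decreasing on the interval where $\pi<\sigma\eta<3\pi/2$ and $\eta<\pi/2$. The three angles are equal, and $K$ is equilateral.
\end{proof}

\section{Frequency arguments}

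In this section we prove Theorem \ref{T5}, in the more precise form of Proposition \ref{freq}. We assume that $\Phi$ is smooth and convex, with $|\nabla\Phi|\le k$ and $\Phi(0)=0$.

With $a=\nabla\Phi(w)\in\C$, the system \eqref{LS} reads $2Z_{\bar w}=a\overline{Z_{\bar w}}-\bar a\overline{Z_w}$, or
\begin{equation}\label{Bel}
Z_{\bar w}=-\frac{a^2Z_w+2\bar a\,\overline{Z_w}}{4-|a|^2}.
\end{equation}
In particular $|Z_{\bar w}|\le k|Z_w|$. We use three standard facts from \cite[Chapters 3, 5, 6 and 8]{AIM}.

\smallskip

(Q1) If $|\gamma_1|+|\gamma_2|\le k$ in $\C$ and $w_1,z_1\ne0$, the equation $Z_{\bar w}=\gamma_1Z_w+\gamma_2\overline{Z_w}$ has a solution which is a quasiconformal homeomorphism of $\C$, with $Z(0)=0$ and $Z(w_1)=z_1$. By elliptic regularity it is smooth if $\gamma_1,\gamma_2$ are smooth.

(Q2) The quasiconformal homeomorphisms of $\C$ with $|Z_{\bar w}|\le k|Z_w|$, $Z(0)=0$ and $|Z(1)|=1$ form a compact family for locally uniform convergence.

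(Q3) A nonconstant smooth map $g$ of a planar domain with $|Dg|^2\le C\det Dg$ is a holomorphic function composed with an orientation preserving homeomorphism. So its zeros are isolated and have positive index.

\smallskip

We introduce polar coordinates adapted to $\Phi$. The function $r\mapsto r^2-\Phi(re^{i\theta})^2$ has derivative at least $2(1-k^2)r$. Hence we can describe $w=re^{i\theta}\ne0$ by $(s,\theta)$, where
\begin{equation}\label{coord}
e^{2s}=r^2-\Phi(w)^2 .\qquad\text{We set}\quad h(s,\theta):=\frac{\Phi(w)}r,\quad\text{so that}\quad r=\frac{e^s}{\sqrt{1-h^2}} .
\end{equation}
Note that $|h|\le k$. The failure of $\Phi$ to be homogeneous at the scale $e^s$ is measured by
$$\eps(s):=\int_0^{2\pi}h_s(s,\theta)\,d\theta,\qquad h_s=\p h/\p s .$$

\begin{lem}\label{cones}
We have $h_s\ge0$ and $\int_\R\eps\,ds\le4\pi$. There is $k'<1$, depending only on $k$, such that for each $s$ the function $h(s,\cdot)$ is admissible with constant $k'$, and
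$$\|h(s,\cdot)-h_{K_s}\|_{L^\infty}\le C\eps(s)$$
for some compact convex set $K_s\subset\{|a|\le k'\}$.
\end{lem}

\begin{proof}
Write $\nabla\Phi=(b_1+ib_2)e^{i\theta}$. By convexity $b_1\ge h$. From \eqref{coord},
\begin{equation}\label{dh}
dh=(b_1-h)\,d\log r+b_2\,d\theta,\qquad d\log r=ds+\frac{h\,dh}{1-h^2},
\end{equation}
and so
$$h_s=\frac{(1-h^2)(b_1-h)}{1-b_1h}\ge0,\qquad h_\theta=\frac{(1-h^2)\,b_2}{1-b_1h}.$$
Since $|h|\le k$, the bound on $\int\eps$ follows. Using $(1-b_1h)^2\ge(1-h^2)(1-b_1^2)$ we find
$$1-h^2-h_\theta^2\ge\frac{(1-h^2)^2(1-b_1^2-b_2^2)}{(1-b_1h)^2}\ge c,$$
which is admissibility.

Fix $s$, and let primes denote derivatives in $\theta$. Convexity gives $(\Phi(w))''\ge\nabla\Phi\cdot w''$, that is, $(rh)''\ge b_1(r''-r)+2b_2r'$. By \eqref{dh}, $b_2=h'-(b_1-h)r'/r$, and we obtain
$$h''+h\ge(b_1-h)\Big(\frac{r''}r-1-2\frac{r'^2}{r^2}\Big)\ge(b_1-h)\Big(\frac{h(h''+h)}{1-h^2}-C\Big).$$
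Therefore $(1-b_1h)(h''+h)\ge-C(b_1-h)$, and so $h''+h\ge-C_1h_s$. Let
$$\gamma(\theta):=C_1\int_{\theta-\pi}^\theta\sin(\theta-t)\,h_s(s,t)\,dt .$$
Then $\|\gamma\|_{C^1}\le C\eps(s)$ and $\gamma''+\gamma=C_1(h_s(s,\theta)+h_s(s,\theta-\pi))$. Thus $(h+\gamma)''+(h+\gamma)\ge0$, and $h+\gamma$ is the support function of a convex set. If $\eps(s)\le c$, then $h+\gamma$ is admissible with a slightly larger constant, and we take this set as $K_s$. Otherwise we take $K_s=\{0\}$.
\end{proof}

\begin{prop}\label{freq}
Let $Z$ be as in Theorem $\ref{T5}$, and let $M(s):=|Z(e^s)|$. Then for $s_1\le s_2$,
$$\log\frac{M(s_2)}{M(s_1)}\le C+\int_{s_1}^{s_2}\big(\nu(h(s,\cdot))-1\big)\,ds .$$
\end{prop}

\begin{proof}
By \eqref{LS} there is a function $P:\C\to\C$ with
$$dP=Z\,dw+\bar Z\,d\Phi,\qquad P(0)=0 .$$
Let $N,Q$ be the maps associated to $h(s,\cdot)$ as in \eqref{N}. Since $e^sN\zeta=w\zeta+\Phi(w)\bar\zeta$,
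\begin{equation}\label{dP}
P_s=e^s(N+N_s)Z,\qquad P_\theta=e^sN_\theta Z,\qquad\text{and}\quad|N_s|\le Ch_s .
\end{equation}
For fixed $s$ we give the real space $L^2(S^1;\C)$ the inner product
$$(p,q):=\int_0^{2\pi}p\times Qq\,d\theta,$$
whose norm $\|\cdot\|$ is comparable to the usual one. The operator $\cD:=Q^{-1}\p_\theta$ satisfies $(p,\cD q)=\int p\times q_\theta$. It is self-adjoint on $H^1(S^1;\C)$ with compact resolvent, and its eigenfunctions are the periodic solutions of \eqref{ODE}. By \eqref{dP},
\begin{equation}\label{DP}
\cD P=e^sNZ,\qquad P_s=\cD P+e^sN_sZ .
\end{equation}
Define
$$H:=\|P\|^2,\qquad D:=(P,\cD P),\qquad\mu:=\frac DH,\qquad V:=\frac{\|\cD P-\mu P\|^2}H .$$

{\bf Step 1.} \emph{Both $H$ and $D$ are comparable to $e^{2s}M^2$. In particular $c\le\mu\le C$.}

Apply (Q2) to $Z(e^s\,\cdot)/M(s)$. The curve $\Gamma_s=\{w(s,\theta)\}$ lies in $\{e^s\le|w|\le Ce^s\}$. On and inside $\Gamma_s$ we have $|Z|\le CM$, and also $|Z|\ge cM$ where $|w|\ge e^s/2$. Moreover the functions $\theta\mapsto Z/M$ on $\Gamma_s$ have winding number $1$ and a modulus of continuity which depends only on $k$.

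It follows that $|P|+|P_\theta|\le Ce^sM$ on $\Gamma_s$. Hence $H\le Ce^{2s}M^2$ and $D\le Ce^sM\sqrt H$. On the other hand $D=\int P\times P_\theta\,d\theta$ is twice the integral, inside $\Gamma_s$, of the Jacobian
$$|P_w|^2-|P_{\bar w}|^2=|Z+\tfrac12\bar a\bar Z|^2-|\tfrac12a\bar Z|^2\ge(1-k)|Z|^2,\qquad a=\nabla\Phi .$$
So $D\ge ce^{2s}M^2$, and Step 1 follows.

\medskip

{\bf Step 2.} \emph{We have $\int_\R V\,ds\le C$.}

Use \eqref{key} with the parameter $s$ and with $p=P$. Since $|X|\le Ch_s$, we get $|\int P\times Q_sP\,d\theta|\le C\eps H$. Together with \eqref{DP} this gives
$$H'=2D+O(\eps H),\qquad D'=2\int_0^{2\pi}P_s\times P_\theta\,d\theta=2\|\cD P\|^2+O(\eps H).$$
Therefore
\begin{equation}\label{mono}
(\log H)'=2\mu+O(\eps),\qquad\mu'=2V+O(\eps).
\end{equation}
Since $\mu$ is bounded and $\int\eps\le4\pi$, Step 2 follows.

\medskip

{\bf Step 3.} \emph{For every $s$ we have $\mu\le\nu+CV$, where $\nu=\nu(h(s,\cdot))$.}

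We may assume that $\mu>\nu$ and, since $\mu\le C$, that $V$ is smaller than a constant of our choice. Multiply $Z$ by a positive number so that $e^sM=1$. The function $f:=\cD P-\mu P$ has a modulus of continuity depending only on $k$, and $\|f\|\le C\sqrt V$. So it is uniformly small. By \eqref{N} and \eqref{DP}, $|\cD P|\ge c$ and $\cD P$ has winding number $2$. Hence $|P|\ge c$, and $P$ has winding number $2$ as well.

Since $P_\theta=\mu QP+Qf$, the argument of $P$ solves \eqref{omega} with parameter $\mu$, up to an error of $L^1$ norm at most $C\sqrt V$. By Gronwall's inequality there is $c_0>0$, depending only on $k$, such that \eqref{omega} with parameter $\mu+c_0$ has a solution with increment less than $5\pi$. Then all increments are less than $6\pi$, for all parameters up to $\mu+c_0$. An eigenfunction of $\cD$ with eigenvalue greater than $\nu$ has increment greater than $4\pi$, hence at least $6\pi$. We conclude that $\cD$ has no eigenvalues in $(\nu,\mu+c_0)$. By the spectral theorem,
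$$0\le\frac1H\big((\cD-\nu)P,(\cD-\mu-c_0)P\big)=V-c_0(\mu-\nu),$$
and Step 3 is proved.

\medskip

By \eqref{mono} and Step 3, $(\log H)'\le2\nu(h(s,\cdot))+C(V+\eps)$. We integrate this inequality and use Steps 1 and 2.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T5}$]
Subtracting a constant, we may assume $\Phi(0)=0$. By Lemma \ref{cones}, Lemma \ref{basic} and Theorem \ref{T4},
$$\nu(h(s,\cdot))\le\nu(K_s)+C\eps(s)\le1+1/\alpha_*+C\eps(s).$$
Proposition \ref{freq} gives $M(s_2)\le Ce^{(s_2-s_1)/\alpha_*}M(s_1)$. By (Q2), $|Z(w)|$ is comparable to $M(\log|w|)$, and \eqref{growth} follows.
\end{proof}

\section{Reduction to a linear system}

It remains to transfer the estimates for \eqref{LS} to solutions of \eqref{F}.

First we justify \eqref{Phi}. The Hessian is determined by $v_{z\bar z}\in\R$ and $v_{zz}\in\C$, and its eigenvalues are $2v_{z\bar z}\pm2|v_{zz}|$. By ellipticity $\{F\ge0\}$ is the epigraph $\{v_{z\bar z}\ge\Phi(v_{zz})\}$ of a function $\Phi$, with $|\Phi(0)|\le C|F(0)|$. This function is convex because $F$ is concave. The difference of two matrices in $\{F=0\}$ has eigenvalues $e_1\ge0\ge e_2$ with $\lambda e_1\le\Lambda|e_2|$ and $\lambda|e_2|\le\Lambda e_1$. So $\Phi$ is Lipschitz with constant $k=(\Lambda-\lambda)/(\Lambda+\lambda)$. For the Bellman equation,
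$$\Phi(w)=\max_{a\in K}a\cdot w .$$

If $v$ and $\Phi$ are smooth and $w=v_{zz}$, then $dv_z=w\,dz+\Phi(w)\,d\bar z$, and therefore
\begin{equation}\label{weq}
dz\wedge dw+d\bar z\wedge d(\Phi(w))=0 .
\end{equation}
The map $w$ need not be invertible. The next lemma allows us to work only with homeomorphic solutions of \eqref{LS}.

\begin{lem}[Comparison]\label{comp}
Let $\Phi$ be smooth with $|\nabla\Phi|\le k$. Let $w$ be a smooth solution of \eqref{weq} in $\overline B_R$, and $Z$ a smooth solution of \eqref{LS} in $\C$. If $Z(w(z))=z$ at two distinct points of $B_R$, then
$$\max_{\p B_R}|Z\circ w|\ge R .$$
\end{lem}

\begin{proof}
Let $g(z):=z-Z(w(z))$. Equation \eqref{weq} says that $2w_{\bar z}=\bar aw_z+a\overline{w_{\bar z}}$ with $a=\nabla\Phi(w)$, so $|w_{\bar z}|\le k|w_z|$. At a point where $Dw=0$, $Dg$ is the identity. At any other point $Dw$ is invertible, and
$$Dg=\big((Dw)^{-1}-DZ\big)\,Dw .$$
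By \eqref{weq}, the linear map $(Dw)^{-1}$ satisfies the same relation \eqref{Bel} as $DZ$, with the same $a$. This relation is $\R$-linear, so the difference satisfies it too. Hence $|Dg|^2\le C\det Dg$ everywhere.

If $|Z\circ w|<R$ on $\p B_R$, then $g$ has winding number $1$ there. By (Q3) it has only one zero in $B_R$, a contradiction.
\end{proof}

The examples come from the same correspondence, read backwards.

\begin{lem}[Homogeneous solutions]\label{hom}
If $\nu=\nu(K)>2$, then \eqref{BE} has a nonzero $C^2$ solution in $\R^2$, homogeneous of degree $2+1/(\nu-1)$.
\end{lem}

\begin{proof}
Use the coordinates \eqref{coord}, in which $h=h_K(\theta)$. Let $p$ be a periodic solution of \eqref{ODE} with winding number $2$, and set
$$\zeta:=N^{-1}p,\qquad P:=e^{\nu s}p(\theta),\qquad Z:=\nu e^{(\nu-1)s}\zeta(\theta).$$
Then $P_s=e^sNZ$ and $P_\theta=e^sN_\theta Z$, that is, $dP=Z\,dw+\bar Z\,d\Phi$ a.e. By \eqref{N}, $\zeta$ has winding number $1$. Moreover $\zeta'=(\nu-1)N^{-1}Qp$, so
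$$\zeta\times\zeta'=(\nu-1)\,p\times Qp\ge c|p|^2 .$$
Thus $w\mapsto Z$ is a homeomorphism of $\C$, homogeneous of degree $\nu-1$ and locally bi-Lipschitz away from $0$. Let $w(z)$ be its inverse, and let $f:=wz+\Phi(w)\bar z-P(w)$. Then $df=w\,dz+\Phi(w)\,d\bar z$, so $f\in C^1$. Since $f_{\bar z}$ is real, the form $f\,dz+\bar f\,d\bar z$ is closed, and equals $dv$ for a real function $v$ with $v(0)=0$. This $v$ has the stated homogeneity, $v_{zz}=w$, and $v_{z\bar z}=\Phi(w)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T1}$]
Let $\Phi_\delta$ be the mollification of $\Phi$ at scale $\delta$. It is convex, $|\nabla\Phi_\delta|\le k$, and $|\Phi_\delta-\Phi|\le\delta$. Let $v^\delta$ solve $v^\delta_{z\bar z}=\Phi_\delta(v^\delta_{zz})$ in $B_{7/8}$, with $v^\delta=v$ on the boundary. By the comparison principle $v^\delta\to v$ uniformly. By the Evans--Krylov and Schauder estimates (see \cite{CC}), $v^\delta$ is smooth in the interior and
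$$\|v^\delta\|_{C^2(B_{3/4})}\le C\big(\|v\|_{L^\infty(B_1)}+|F(0)|+\delta\big).$$
Let $\rho$ be the oscillation of $v^\delta_{zz}$ in $B_{3/4}$. Since $\Phi_\delta$ is Lipschitz, it suffices to prove that
\begin{equation}\label{goal}
|v^\delta_{zz}(z_0+z_1)-v^\delta_{zz}(z_0)|\le C\rho\,|z_1|^{\alpha_*}\qquad\text{for }z_0\in B_{1/2},\ z_1\in B_{1/4}.
\end{equation}
Set
$$w_0:=v^\delta_{zz}(z_0),\qquad w(z):=v^\delta_{zz}(z_0+z)-w_0,\qquad\tilde\Phi(w):=\Phi_\delta(w_0+w)-\Phi_\delta(w_0).$$
Then $w$ solves \eqref{weq} with $\tilde\Phi$. We may assume $w_1:=w(z_1)\ne0$. By (Q1) there is a smooth homeomorphism $Z$ which solves \eqref{LS} with $\tilde\Phi$, such that $Z(0)=0$ and $Z(w_1)=z_1$. Lemma \ref{comp}, applied with the two points $0$ and $z_1$, gives $\max_{|w|\le\rho}|Z|\ge1/4$. Since $Z$ is open, this maximum is attained on $|w|=\rho$. Now Theorem \ref{T5} yields
$$\frac14\le C\left(\frac\rho{|w_1|}\right)^{1/\alpha_*}|z_1|,$$
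which is \eqref{goal}.

For the optimality, take three matrices $A$ whose points $a_A$ are the vertices of an extremal triangle from Lemma \ref{equi}, and apply Lemma \ref{hom}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T2}$]
The homogeneous solution is given by Lemma \ref{hom}. For the estimate we repeat the previous proof. We only need \eqref{growth} for $\tilde\Phi$, with $\alpha$ in place of $\alpha_*$ and with a constant independent of $w_0$ and $\delta$. Let $h$, $\eps$, $K_s$ be associated to $\tilde\Phi$ as in Section 3, and let $e^{s_0}:=|w_0|+\delta$. By Proposition \ref{freq} it is enough to show that
\begin{equation}\label{two}
\nu(h(s,\cdot))\le\max\{\nu(K),2\}+Ce^{-|s-s_0|}+C\eps(s).
\end{equation}

{\it Case 1: $s\ge s_0$.} We have $|\tilde\Phi-\Phi|\le2e^{s_0}$ in $\C$. Hence $|h(s,\cdot)-h_K|\le2e^{s_0-s}$, and \eqref{two} follows from Lemma \ref{basic}.

\smallskip

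{\it Case 2: $s<s_0$.} We claim that for some unit vector $\xi$,
\begin{equation}\label{flat}
|\p_\xi\tilde\Phi(w)-\p_\xi\tilde\Phi(0)|\le Ce^{-s_0}|w|\qquad\text{in }\C .
\end{equation}
If $|w_0|\le\delta$, this follows from $|D^2\Phi_\delta|\le C/\delta$. Otherwise take $\xi=w_0/|w_0|$. Since $\Phi$ is homogeneous of degree one, Euler's relation gives, for a.e.\ $y$,
$$|\p_\xi\Phi(y)-\Phi(\xi)|\le2\left|\frac y{|y|}-\xi\right|\le4\,\frac{|y-w_0|}{|w_0|}.$$
After mollification we obtain $|\p_\xi\tilde\Phi(w)-\Phi(\xi)|\le4(|w|+\delta)/|w_0|$ in $\C$, and $|\nabla\p_\xi\tilde\Phi|\le C/|w_0|$ in $B_\delta$. These bounds give \eqref{flat} for $|w|\ge\delta$ and for $|w|<\delta$ respectively.

By \eqref{flat}, $h(s,\theta)=\pm\p_\xi\tilde\Phi(0)+O(e^{s-s_0})$ when $e^{i\theta}=\pm\xi$. So $K_s$ lies in a strip of width $C(e^{s-s_0}+\eps(s))$. It is then within this Hausdorff distance of a segment joining two of its points which are extreme in the direction of the strip. Now \eqref{two} follows from \eqref{seg}, Lemma \ref{basic} and Lemma \ref{cones}.
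\end{proof}

\begin{proof}[Proof of Theorem $\ref{T3}$]
Conjugating $A$ by a rotation of angle $\pi/m$ multiplies $a_A$ by $e^{\pm2\pi i/m}$. Hence $\nu(K)\le2$ by Theorem \ref{T4}, and Theorem \ref{T2} applies with $\alpha=1$. Pucci's equations correspond, up to changing the sign of $v$, to $\mathcal A=\{\lambda I\le A\le\Lambda I\}$, which is invariant under all rotations.
\end{proof}

\begin{rem}
Apply Theorem \ref{T1} to $R^{-2}v(Rx)$ and let $R\to\infty$. It follows that a global solution of \eqref{F} in $\R^2$ with $v=o(|x|^{2+\alpha_*})$ at infinity is a polynomial of degree at most $2$. Together with Lemmas \ref{equi} and \ref{hom}, this shows that the degrees in $(2,3)$ of nonzero homogeneous solutions to concave equations in 2D fill exactly the interval $[2+\alpha_*,3)$.
\end{rem}

\end{document}
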